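\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\bS}{\mathbb S}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Affine restriction to arbitrary polynomial surfaces in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove restriction estimates with affine surface measure for the graph of any real polynomial in two variables, with constants depending only on the degree and the exponent. In adjoint form they hold on the scaling line for $q>13/4$. The previous range was $q>4$, and the new one contains the endpoint affine Stein--Tomas inequality. The proof applies to every surface definable in an o-minimal structure. In all dimensions, we also remove the rotational symmetry from a conditional theorem of Stovall.
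\end{abstract}

\maketitle

\section{Introduction}

Restriction estimates for a hypersurface deteriorate where its curvature degenerates. Affine surface measure is expected to repair this, uniformly over families of hypersurfaces that do not oscillate. Assuming the elliptic restriction conjecture, Stovall \cite{St17} proved such a result for the graphs of $\xi\mapsto Q(|\xi|)$, where $Q$ is an even polynomial with non-negative coefficients, and proposed arbitrary polynomials as the natural setting. We treat arbitrary polynomials in $\R^3$, unconditionally and beyond the bilinear range.

Let $P$ be a real $C^2$ function on an open subset of $\R^d$, $d\ge2$. Put
$$
\Xi(\xi)=(P(\xi),\xi),\qquad H=\det D^2P,\qquad \Lambda=|H|^{\frac1{d+2}},\qquad d\sigma=\Lambda\,d\xi,
$$
and, for $y=(t,x)\in\R^{1+d}$,
$$
\cE f(y)=\int e^{iy\cdot\Xi(\xi)}f(\xi)\,d\xi,\qquad \cA f=\cE(\Lambda f).
$$
We study the affine invariant inequality
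\begin{equation}\label{E:main}
\|\cA f\|_{L^q(\R^{1+d})}\le C\|f\|_{L^p(\sigma)},\qquad p'=\tfrac{dq}{d+2},
\end{equation}
which is dual to $\|\widehat F\circ\Xi\|_{L^{p'}(\sigma)}\le C\|F\|_{q'}$. Its conjectured range is $q>\frac{2(d+1)}d$.

A \emph{tame family} is a family of such functions $P$ that is definable, as a family, in an o-minimal expansion of the real field \cite{vdD}. The polynomials of degree at most $N$ form one. A reader interested only in these may read ``definable'' as ``semialgebraic'' throughout.

\begin{theorem}\label{T:main}
Let $d=2$ and $q>\frac{13}4$. Then \eqref{E:main} holds for every real polynomial $P$, with $C$ depending only on $q$ and the degree of $P$. More generally, it holds uniformly for $P$ in any tame family.
\end{theorem}

The curvature may change sign and may vanish in any way. At $q=4$ we obtain the affine Stein--Tomas inequality $L^2(\sigma)\to L^4$, which was left open for polynomials in \cite{Li}. Some hypothesis like tameness is needed, since \eqref{E:main} fails for certain smooth oscillating surfaces \cite{CZ,Li}.

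Our second result holds in every dimension. Write $\mathcal R^*(q_0)$ for the hypothesis used in \cite{St17}: for some integer $n$, \eqref{E:main} holds at $q_0$ uniformly for phases on the unit ball that lie in a bounded subset of $C^n$ and whose Hessian eigenvalues lie in a compact subset of $(0,\infty)$.

\begin{theorem}\label{T:cond}
Let $d\ge 2$, and assume $\mathcal R^*(q_0)$ for some $q_0>\frac{2(d+1)}d$. Let $c_*>0$, and let $P$ be a polynomial with $D^2P\ge c_*(\Delta P)I\ge0$ on $\R^d$. Then \eqref{E:main} holds for all $q>q_0$, with a constant that depends on $P$ only through $c_*$ and the degree.
\end{theorem}

This contains \cite[Theorem 1.1]{St17}. Indeed, if $Q$ is even, of degree $N$, with non-negative coefficients, then the Hessian eigenvalues $Q''(r)$ and $Q'(r)/r$ have ratio between $1$ and $N-1$. The theorem also covers non-radial phases such as $\sum a_i|\xi-\xi_i|^{2k_i}$ with $a_i\ge0$.

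We do not prove the whole conjecture. For general polynomials, the range $3<q\le\frac{13}4$ in $\R^3$ remains open, and in higher dimensions we do not improve the known range $q>4$.

\subsection*{Sketch of proof}
We normalize the image of $\nabla P$, rather than the surface. After an affine change of variables, this image fills out the unit disc and $\|D^2P\|\sim1$. The domain may now be very long and $H$ may be very small. Even so, polynomial partitioning controls the broad part of $\cE f$, because it needs curvature in only one direction (Theorem~\ref{T:broad}). The narrow part splits, with bounded overlap, into pieces whose gradient images lie in thin strips. We normalize these again and iterate.

This gives \eqref{E:main} with a small loss. To remove the loss, we show that the part of $f$ that matters at a given height lives on a few sets, each nondegenerate in its own affine frame. Nearby frames can be merged, and distant frames hardly interact.

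\subsection*{Prior results}
For arbitrary polynomials, Oberlin \cite{Ob} proved a uniform restricted estimate at $q=4$ in every dimension, and hence \eqref{E:main} for $q>4$. In $\R^3$, Li \cite{Li} obtained the $L^2\to L^4$ estimate for compact smooth surfaces, with either an $R^\eps$ loss or an extra factor $|H|^\eps$ in the measure. Loss-free $L^2$ estimates were known for special classes, including homogeneous polynomials \cite{CKZ}. Results for degenerate surfaces beyond the Stein--Tomas range have required radial, additive or similar structure; see \cite{St17,BMV17,SS}.

More is known for a fixed compact surface in $\R^3$ with nonvanishing curvature. The exponent $\frac{13}4$ is due to Guth \cite{G1} for positive curvature and to \cite{CL,BMV23,GO} for negative curvature. It was lowered to $\frac{22}7$ in \cite{WW,DW,GLX}, and Craig--Stovall \cite{CS} reached the scaling line in that range for a class containing the analytic hyperbolic surfaces. The recent manuscript \cite{OAI} gives $q>3$ for positive curvature; see also \cite{Hyp} on the hyperbolic paraboloid. These results do not give the uniformity in \eqref{E:main} as the curvature degenerates.

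Several ideas below are borrowed. The broad--narrow method is from \cite{BG}, and Section~\ref{S:ind} follows \cite{G1,G2}. Our good pairs are a one-sided form of Lee's condition \cite{Lee}, and the use of strips in the narrow case has precedents in \cite{CL,BMV23,GO,GLX}. Lemma~\ref{L:sparse} is a metric version of Tao's sparse decomposition \cite{Tao}. The first Jacobian in Section~\ref{S:removal} is Oberlin's \cite{Ob}. The plan of reaching the scaling line through the structure of near-extremizers appears in \cite{St19,CS}.

\subsection*{Notation}
Implicit constants and exponents $C$ may depend on $d$ and on the tame family. Implicit constants may also depend on small parameters such as $\eps,\delta$, but exponents $C$ do not. Given a ball or cube $B$ of size $\rho$, we let $\varphi_B$ be a translate and dilate of a fixed Schwartz function, with $|\varphi_B|\ge1$ on $B$ and Fourier support in $B(0,1/\rho)$.

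\section{Broad restriction: Statement of result}\label{S:statement}

The functions $cP(A\xi+\xi_0)+b\cdot\xi+b_0$, with $P$ in a tame family, $c>0$ and $A$ invertible, again form a tame family. All constants will be uniform over this larger family. We use tameness through two facts.

\begin{itemize}
\item[(T1)] The members of a definable family of sets have boundedly many connected components \cite{vdD}.
\item[(T2)] Each member of a definable family of sets is a disjoint union of boundedly many definable \emph{quasiconvex} sets. This means that any two points of such a set are joined within it by a path of length at most $C$ times their distance, with $C$ uniform over the family \cite{KP}.
\end{itemize}

By (T1) and the area formula, for a definable family of $C^1$ maps $\Psi$ between open subsets of $\R^m$,
\begin{equation}\label{E:area}
\int_{\Psi^{-1}(Y)}|\det D\Psi|\lesssim|Y|;\qquad\text{in particular,}\qquad\int_{(\nabla P)^{-1}(V)}|H|\lesssim|V|.
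\end{equation}

For $L\ge2$, let
$$
U_L=U_L(P)=\{\xi:\ |\nabla P(\xi)|,\ \|D^2P(\xi)\|,\ \|D^2P(\xi)^{-1}\|\le L\}.
$$

\begin{lemma}\label{L:reg}
\emph{(a)} $U_L$ is a union of $O(1)$ sets of diameter $O(L^2)$.

\emph{(b)} $|\cE\chi_{U_L}(y)|\le L^C(1+|y|)^{-1/2}$.

\emph{(c)} If $|f|\le\chi_{U_L}$, then $\{|\cA f|>1/L\}$ is covered by $L^C$ unit balls.
\end{lemma}

\begin{proof}
(a) Apply (T2) to $\{(\eta\xi,\nabla P(\xi)):\xi\in U_L\}$, with $\eta>0$ as a parameter. Along a path in $U_L$ we have $|d\xi|\le L|d(\nabla P)|$. So two points $\xi,\xi'$ from the same piece satisfy $|\xi-\xi'|\le CL(\eta|\xi-\xi'|+2L)$. Take $\eta=(2CL)^{-1}$.

(b) By (a) we may assume that $|y|$ is large. Let $\Phi=y\cdot\Xi$. The part of $U_L$ where all $|\partial_j\Phi|\le|y|^{1/2}$ is empty unless $|t|\gtrsim|y|/L$. In that case it has measure at most $L^C|y|^{-d/2}$, by \eqref{E:area}. Split the rest into $d$ definable sets, with $|\partial_j\Phi|>|y|^{1/2}$ on the $j$th. By (T1), a line in the $j$th coordinate direction meets this set in $O(1)$ intervals on which $\partial_j\Phi$ is monotone. Apply van der Corput's lemma on each interval, and then (a).

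(c) Let $y_1,\dots,y_m$ be $D$-separated points of the level set. By duality, Cauchy--Schwarz and (b),
$$
m^2L^{-2}\le L^C\sum_{k,k'}|\cE\chi_{U_L}(y_k-y_{k'})|\le L^{C}(m+m^2D^{-1/2}).
$$
If $D$ is a large power of $L$, this gives $m\le L^C$. Now take a maximal such set of points.
\end{proof}

For the rest of this section $d=2$. Fix $0<\delta<\frac1{100}$, let $R$ be large depending on $\delta$, and put $\kappa=R^{-\delta}$. A \emph{system of tiles} is a collection of $O(\kappa^{-20})$ disjoint quasiconvex Borel sets $\tau\subset U_R$ such that, on each $\tau$,
$$
|\nabla P|\le1,\qquad\tfrac12\le\|D^2P\|\le1,
$$
and $\nabla P$ and $D^2P$ vary by at most $\kappa^4$. A tile may have diameter much larger than $1$. Let $v_\tau$ and $M_\tau$ be the gradient and Hessian of $P$ at some point of $\tau$.

There are unit vectors $e_\tau^\pm$ such that
$$
|\langle M_\tau z^\perp,z^\perp\rangle|\gtrsim|z\wedge e_\tau^+|\,|z\wedge e_\tau^-|,\qquad z\in\R^2.
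$$
If the form on the left is not definite, factor it. Otherwise let both vectors be an eigenvector for its eigenvalue of smaller modulus. Put $\ell^\pm_\tau=v_\tau+\R e_\tau^\pm$.

We call the ordered pair $(\tau,\tau')$ \emph{good} if $\dist(v_{\tau'},\ell_\tau^\pm)\ge\kappa$ for both signs. In that case, if $u$ is a unit vector orthogonal to $v_{\tau'}-v_\tau$, then
\begin{equation}\label{E:good}
|v_{\tau'}-v_\tau|\ge\kappa,\qquad|\langle M_\tau u,u\rangle|\gtrsim\kappa^2.
\end{equation}
A set of tiles is \emph{narrow} if it contains no good pair. For a family of functions $F=(F_\tau)$ and $n\ge0$, define
$$
\Br_nF(y)=\min_{\cN_1,\dots,\cN_n\text{ narrow}}\ \max_{\tau\notin\cN_1\cup\dots\cup\cN_n}|F_\tau(y)|,
$$
where an empty maximum is $0$. This decreases with $n$, and
\begin{equation}\label{E:Br}
\Br_{n+n'}(F+F')\le\Br_nF+\Br_{n'}F',\qquad\Br_1F\le\max_{(\tau,\tau')\text{ good}}|F_\tau F_{\tau'}|^{1/2}.
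\end{equation}
For the second inequality, note that the tiles for which $|F_\tau(y)|$ exceeds its right side form a narrow set.

Finally, a set is \emph{$(R,C_0)$-sparse} if it is a union of at most $R$ balls of radius $R$ with $R^{C_0}$-separated centers.

\begin{theorem}\label{T:broad}
There are $C_0$, independent of $\delta$, and $n=n(\delta)$ with the following property. Let $f$ be supported on a system of tiles, and suppose that
$$
\int_{(\nabla P)^{-1}(\omega)}|f|^2\le\mu\rho^2\qquad\text{for every disc $\omega$, of any radius $\rho$.}
$$
Let $F_\tau=\cE(f\chi_\tau)$. Then for every $(R,C_0)$-sparse set $X$,
$$
\int_X(\Br_nF)^{13/4}\lesssim R^{C\delta}\|f\|_2^3\,\mu^{1/8}.
$$
\end{theorem}

The proof is in Sections~\ref{S:packets} and~\ref{S:ind}.

\section{Proof of the linear results}\label{S:linear}

\subsection{Reduction to regular sets}
Here $d$ is arbitrary. Consider the group of volume preserving linear maps
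$$
g(s,\xi)=(cs+b\cdot\xi,A\xi),\qquad c|\det A|=1.
$$
Such a map takes the graph of $P$ to the graph of $P_g$, where $P_g(A\xi)=cP(\xi)+b\cdot\xi$. It carries $\sigma$ to the affine measure of $P_g$, and it replaces $\cA f$ by $\cA f\circ g^T$. We call $E$ \emph{$(g,L)$-regular} if $AE\subset U_L(P_g)$. Define a pseudometric by
$$
\dist(g,g')=\log\max\{\|g'g^{-1}\|,\|gg'^{-1}\|\}.
$$
By the chain rule,
\begin{equation}\label{E:frame}
\text{$E$ is $(g,L)$-regular and }\dist(g,g')\le\log R\ \Longrightarrow\ \text{$E$ is $(g',(RL)^C)$-regular.}
\end{equation}

\begin{proposition}\label{P:removal}
Let $\cP$ be a tame family closed under multiplication by positive constants, and let $q_0\ge\frac{2(d+1)}d$. Suppose that for every $\eps>0$,
\begin{equation}\label{E:lossy}
|\{|\cA f|>\beta\}|\lesssim_\eps L^\eps\beta^{-q_0}\sigma(E)^{q_0-\frac{d+2}d}
\end{equation}
whenever $P\in\cP$, $L\ge2$, $\beta\ge1/L$, $E$ is $(g,L)$-regular for some $g$, and $|f|\le\chi_E$. Then \eqref{E:main} holds uniformly on $\cP$ for every $q>q_0$.
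\end{proposition}

We prove this in Section~\ref{S:removal}. The next lemma is used both there and here.

\begin{lemma}\label{L:sparse}
Let $0<\eps<1$, $C_1\ge1$ and $L\ge2$. A set of at most $L$ points in a pseudometric space can be partitioned into $O_\eps(L^\eps)$ subsets of the following kind. For some $R$ with $L\le R\le L^{O_{\eps,C_1}(1)}$, the subset is covered by at most $L$ closed balls of radius $\log R$ whose centers are $C_1\log R$-separated.
\end{lemma}

\begin{proof}
Let $\rho_k=(4C_1)^k\log L$, and let $n_k(x)$ count the points within distance $\rho_k$ of $x$. For each $x$ there is $k\le1/\eps$ with $n_{k+1}(x)\le L^\eps n_k(x)$. Sort the points according to $k$. For each $k$, choose as centers a maximal subset with mutual distances greater than $2\rho_k$, and order the centers by decreasing $n_k$. Their $\rho_k$-balls are disjoint, so each center has at most $L^\eps$ earlier centers within distance $\rho_{k+1}-\rho_k$. Color the centers greedily with at most $L^\eps+1$ colors, so that centers this close get different colors. Give each point the color of a center within distance $2\rho_k$, and put $\log R=2\rho_k$.
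\end{proof}

\subsection{The narrow part}
Now let $d=2$, and fix a system of tiles.

\begin{lemma}\label{L:narrow}
There is a collection $\mathcal S$ of sets of tiles with the following properties. Each tile belongs to at most $7$ members of $\mathcal S$. For $s\in\mathcal S$, the convex hull of $\bigcup_{\tau\in s}\nabla P(\tau)$ has area $O(\kappa^{1/2})$. For every $F$ and $n$,
\begin{equation}\label{E:BN}
\Big|\sum_\tau F_\tau\Big|\lesssim_n\kappa^{-20}\Br_nF+\max_{s\in\mathcal S}\Big|\sum_{\tau\in s}F_\tau\Big|.
\end{equation}
\end{lemma}

\begin{proof}
Give the lines that meet the closed unit disc the Hausdorff distance between their intersections with $B(0,2)$. Partition the disc, and this space of lines, into cells of diameter $O(\kappa^{1/2})$, so that a ball of radius $O(\kappa^{1/2})$ meets $O(1)$ cells. We obtain three partitions of the tiles into classes, according to the cell containing $v_\tau$, $\ell_\tau^+$ or $\ell_\tau^-$. Let $\mathcal S$ consist of the nonempty intersections of one, two or three classes taken from different partitions. The gradient image of each class lies in the intersection of the unit disc with a strip of width $O(\kappa^{1/2})$. This proves the first two claims.

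Let $\cN$ be narrow and fix $\tau_0\in\cN$. If $\tau\in\cN$, then $v_\tau$ is within $\kappa$ of one of the lines $\ell_{\tau_0}^\pm$, and $v_{\tau_0}$ is within $\kappa$ of one of the lines $\ell^\pm_\tau$. Either $|v_\tau-v_{\tau_0}|\le\kappa^{1/2}$, or both of these lines are within $O(\kappa^{1/2})$ of the line through $v_\tau$ and $v_{\tau_0}$. Hence $\cN$ is covered by $O(1)$ classes.

At a given point $y$, cover the $n$ narrow sets that realize $\Br_nF(y)$ by $O(n)$ classes. By inclusion--exclusion, the sum of $F_\tau(y)$ over the union of these classes is a signed sum of $O_n(1)$ sums over members of $\mathcal S$. Every other tile contributes at most $\Br_nF(y)$.
\end{proof}

\begin{proposition}\label{P:local}
There is $C_1$ such that the following holds for all $\eps>0$ and $R\ge2$. If $E\subset U_R\cap\{|H|\ge\lambda\}$, $|f|\le\chi_E$, and $X$ is $(R,C_1)$-sparse, then
\begin{equation}\label{E:local}
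\int_X|\cE f|^{13/4}\lesssim_\eps R^\eps\lambda^{-1/2}|E|^{5/4}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $P,X,\lambda$ and a small $\delta$. We may assume that $\lambda\le R^2$. Let $\mathcal M(a)$ be the best constant in front of $\lambda^{-1/2}|E|^{5/4}$ in \eqref{E:local}, among sets $E$ for which the convex hull of $\nabla P(E)$ has area at most $a$. The left side of \eqref{E:local} is $O(R^4|E|^{13/4})$, and $|E|\lesssim R^2a$ by \eqref{E:area}. So we may assume that $R$ is large, and we have $\mathcal M(R^{-10})\lesssim1$. We claim that
\begin{equation}\label{E:rec}
\mathcal M(a)\lesssim(\log R)^{C}\big(R^{C\delta}+\mathcal M(R^{-\delta/4}a)\big).
\end{equation}
Iterating this $O(1/\delta)$ times gives $\mathcal M(\pi R^2)\lesssim R^{C\delta}(\log R)^{C/\delta}$, which suffices.

To prove \eqref{E:rec}, we may assume that the hull has area at least $R^{-10}$. Replace $P$ by $cP(A\xi)+b\cdot\xi$ and transform $f,E,X,\lambda$ accordingly. Both sides of \eqref{E:local} are then multiplied by $c^{-1}|\det A|^{-9/4}$. By John's theorem, we can arrange in this way that the hull lies in the unit disc and has area comparable to $1$. Next split $E$ into $O(\log R)$ parts on which $\nu/2\le\|D^2P\|\le\nu$, and treat each part separately. Replacing $P$ by $\nu P(\xi/\nu)$ leaves the gradient image unchanged and makes $\nu=1$.

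These maps and their inverses have norm at most $R^C$. Thus there is $R_1=R^{C}\ge R$ such that the new $E$ lies in $U_{R_1}$ and, if $C_1$ is large enough, the new $X$ lies in an $(R_1,C_0)$-sparse set. Put $\kappa=R_1^{-\delta}$. Divide the set
$$
U_{R_1}\cap\{|\nabla P|\le1,\ \tfrac12\le\|D^2P\|\le1\}
$$
according to the five entries of $\nabla P$ and $D^2P$, using a grid of mesh a small multiple of $\kappa^4$. Then apply (T2). This produces a system of tiles, with parameter $R_1$, that covers $E$.

In the new coordinates $\lambda\le1$. By \eqref{E:area}, $|E|\lesssim\lambda^{-1}$ and we may take $\mu\sim\lambda^{-1}$ in Theorem~\ref{T:broad}. The broad term in \eqref{E:BN} therefore contributes at most a constant times
$$
R^{C\delta}|E|^{3/2}\lambda^{-1/8}\lesssim R^{C\delta}|E|^{5/4}\lambda^{-3/8}\le R^{C\delta}|E|^{5/4}\lambda^{-1/2}.
$$
For the other term, bound the maximum by the $\ell^{13/4}$ norm and return to the original coordinates. Let $E_s$ be the part of $E$ in the tiles of $s$. The hull of $\nabla P(E_s)$ has area $O(\kappa^{1/2}a)$, which is at most $R^{-\delta/4}a$. Also $\sum_s|E_s|^{5/4}\le7|E|^{5/4}$. This proves \eqref{E:rec}.
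\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}
We verify \eqref{E:lossy} with $q_0=\frac{13}4$ for the enlarged family of Section~\ref{S:statement}. By its invariance, we may assume that $E\subset U_L$. There are $O(\log L)$ dyadic values of $|H|$ on $U_L$. So we may also assume that $\lambda\le|H|<2\lambda$ on $E$, provided we allow $\beta\ge L^{-C}$.

By Lemma~\ref{L:reg}(c), the level set is covered by $L^C$ unit balls. Apply Lemma~\ref{L:sparse} to their centers, with the metric $\log(1+|y-y'|)$. It follows that the level set is covered by $O(L^{C\eps})$ sets $X$, each $(R,C_1)$-sparse for some $L\le R\le L^{O_\eps(1)}$. Use Proposition~\ref{P:local} with an exponent $\eps'$ so small that $R^{\eps'}\le L^\eps$. This gives
$$
\int_X|\cA f|^{13/4}\lesssim L^\eps\lambda^{\frac{13}{16}-\frac12}|E|^{5/4}\sim L^\eps\sigma(E)^{5/4}.
$$
Chebyshev's inequality yields \eqref{E:lossy}, and Proposition~\ref{P:removal} finishes the proof. \qed

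\subsection{Proof of Theorem~\ref{T:cond}}
Let $\cP$ consist of the polynomials of degree at most $N$ that satisfy the hypothesis, and write $h=\Delta P$.

Suppose that $h\not\equiv0$. Then $h$ has finitely many zeros. Otherwise $D^2P$ vanishes on an arc, so $\nabla P$ is constant there. After subtracting a linear function, the convex polynomial $P$ attains its minimum along the arc. It is then constant on a segment, hence on a line, and hence by convexity on all parallel lines. This makes $D^2P$ singular everywhere and forces $h\equiv0$. By (T1), the number of zeros is at most some $J\ge2$ depending only on $d$ and $N$.

Modulo affine functions, the $P\in\cP$ with $\max_{[0,1]^d}h=1$ form a compact set. By compactness and scaling, for each $\eta>0$ there is $c_\eta>0$ with this property: if $P\in\cP$ is not affine and $Q$ is a cube, then
$$
\{\xi\in Q:h(\xi)\le c_\eta\max\nolimits_Qh\}
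$$
is covered by $J$ cubes whose side is $\eta$ times that of $Q$. The rest of $Q$ is covered by $O_\eta(1)$ balls on which $h\sim_\eta\max_Qh$. On each such ball, an affine rescaling makes $P$ elliptic with uniform parameters, because all norms on polynomials of degree at most $N$ are equivalent. So $\mathcal R^*(q_0)$ gives \eqref{E:main} at $q_0$ on the rest of $Q$, with constant $O_\eta(1)$.

Now let $E$ be nonempty and $(g,L)$-regular. On $E$, the matrix $D^2P$ has condition number $O(1)$, while $cA^{-T}D^2P\,A^{-1}$ has condition number at most $L^2$. Hence $A$ has condition number $O(L)$. By \eqref{E:frame} we may replace $A$ by a scalar and $L$ by $L^C$. Then $P_g\in\cP$, so we may assume that $E\subset U_L$.

Cover $E$ by $O(1)$ cubes of side $O(L^2)$, and iterate the covering above $k$ times. The part of $E$ in the cubes of the last generation has affine measure at most $L^C(J\eta^d)^k$. For small $\eta$, this is less than $\beta/2$ with $k\le 1+C\log L/\log(1/\eta)$. That part contributes at most $\beta/2$ to $|\cA f|$. The remainder is handled by $O(J^{k})$ applications of the elliptic estimate, and $J^k\lesssim L^{\eps/q_0}$ if $\eta$ is small. The triangle and Chebyshev inequalities give \eqref{E:lossy}, and Proposition~\ref{P:removal} applies. \qed

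\section{Removal of the loss}\label{S:removal}

In this section we prove Proposition~\ref{P:removal}. By approximation, we only consider sets $E$ contained in compact subsets of $\{H\ne0\}$.

\begin{lemma}\label{L:conc}
Let $\eta>0$ be small, $\sigma(E)\le1$, $|f|\le\chi_E$, and $|\{|\cA f|>\eta\}|>\eta$.

\emph{(a)} There are $E'\subset E$ and $g$ such that $\sigma(E')\ge\eta^C$ and, on $AE'$,
$$
1\le|\det D^2P_g|\le\eta^{-C},\qquad|\nabla P_g|\le\eta^{-C}.
$$

\emph{(b)} If $1\le|H|\le\eta^{-1}$, $|\nabla P|\le\eta^{-1}$ and $\|(D^2P)^{-1}\|\ge\Gamma$ on $E$, then $\Gamma\le\eta^{-C}$.
\end{lemma}

\begin{proof}
Write $\Xi_j=\Xi(\xi_j)$ and $v_j=\nabla P(\xi_j)$. The map $(\xi_0,\xi_1)\mapsto\Xi_0+\Xi_1$ is a submersion where $v_0\ne v_1$, which is almost everywhere on $E^2$. So the pushforward of $(\sigma\otimes\sigma)|_{E^2}$ has a density $\varrho$, and $(\cA f)^2$ is the Fourier transform of a function dominated by $\varrho$.

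Let $Y=\{\varrho>c\eta^5\}$ with $c$ small. The part of that function outside $Y$ has squared $L^2$ norm at most $c\eta^5$. Its Fourier transform therefore exceeds $\eta^2/2$ only on a set of measure at most $\eta$. By hypothesis, the part on $Y$ must have $L^1$ norm at least $\eta^2/2$. Thus
\begin{equation}\label{E:Y}
|Y|\lesssim\eta^{-5},\qquad\sigma\otimes\sigma\,\{(\xi_0,\xi_1)\in E^2:\Xi_0+\Xi_1\in Y\}\ge\eta^2/2.
\end{equation}

(a) Put
\begin{gather*}
E(\xi_0)=\{\xi_1\in E:\Xi_0+\Xi_1\in Y,\ |H(\xi_1)|\ge|H(\xi_0)|\},\\
\mathcal D(\xi_0)=\int_{E(\xi_0)^d}|\det(v_1-v_0,\dots,v_d-v_0)|\,d\xi_1\cdots d\xi_d.
\end{gather*}
The determinant is, up to sign, the Jacobian of $(\xi_0,\dots,\xi_d)\mapsto(\Xi_0+\Xi_j)_{j=1}^d$. So \eqref{E:area} gives $\int_E\mathcal D\,d\xi_0\lesssim|Y|^d$. By symmetry, $\int_E\sigma(E(\xi_0))\,d\sigma(\xi_0)\ge\eta^2/4$. Hence there is $\xi_0\in E$ with
$$
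\sigma(E(\xi_0))\gtrsim\eta^2,\qquad\mathcal D(\xi_0)/\Lambda(\xi_0)\le\eta^{-C}.
$$
Both quantities are invariant under the maps $g$, so we may assume that $|H(\xi_0)|=1$ and $v_0=0$.

For $k\ge0$ let $E^k=E(\xi_0)\cap\{2^k\le|H|<2^{k+1}\}$, and suppose that $|E^k|>0$. Consider the zonoid with support function $e\mapsto\int_{E^k}|e\cdot\nabla P|\,d\xi$. Its volume is $\frac{2^d}{d!}\int_{(E^k)^d}|\det(v_1,\dots,v_d)|$; see \cite[Section 5.3]{Sch}. By John's theorem it lies in a centered ellipsoid $K$ with $|K|\le\eta^{-C}$. In coordinates where $K$ is the unit ball, $\int_{E^k}|\nabla P|\le d$. Therefore $\nabla P$ maps at least half of $E^k$ into
$$
K_k=2d|E^k|^{-1}K.
$$
By \eqref{E:area}, $2^k|E^k|\lesssim|K_k|\le\eta^{-C}|E^k|^{-d}$. Equivalently,
$$
\sigma(E^k)^{d+1}\le\eta^{-C}2^{-k/(d+2)}.
$$
It follows that $\sigma(E^k)\ge\eta^C$ for some $k$ with $2^k\le\eta^{-C}$. For this $k$ we have $|K_k|\le\eta^{-C}$. Let $E'=E^k\cap(\nabla P)^{-1}(K_k)$, and make $K_k$ a ball by a further map with $c=1$ and $b=0$.

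(b) Let $M_1=D^2P(\xi_1)$. For each $j$, the map
$$
(\xi_0,\xi_1)\mapsto\big(\Xi_0+\Xi_1,(\partial_iP(\xi_1))_{i\ne j}\big)
$$
has Jacobian $\pm H(\xi_1)\,(M_1^{-1}(v_1-v_0))_j$, by Cramer's rule. So \eqref{E:area} gives
$$
\int_{E^2}\chi_Y(\Xi_0+\Xi_1)\,|M_1^{-1}(v_1-v_0)|\,d\xi_0\,d\xi_1\le\eta^{-C}.
$$
Hence the pairs in \eqref{E:Y} with $|M_1^{-1}(v_1-v_0)|\ge\Gamma^{1/2}$ have measure at most $\eta^{-C}\Gamma^{-1/2}$. For the other pairs, once $\xi_1$ is fixed, $v_0$ lies in a slab of width $2\Gamma^{-1/2}$ and in $B(0,\eta^{-1})$. By \eqref{E:area}, these pairs also have measure at most $\eta^{-C}\Gamma^{-1/2}$. Now compare with \eqref{E:Y}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:removal}]
It suffices to prove that for every $q>q_0$ and $|f|\le\chi_E$,
\begin{equation}\label{E:weak}
|\{|\cA f|>\alpha\,\sigma(E)\}|\lesssim\alpha^{-q}\sigma(E)^{-\frac{d+2}d},\qquad0<\alpha<1.
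\end{equation}
Indeed, this is the restricted weak type form of \eqref{E:main}, and Marcinkiewicz interpolation gives the strong type because $p\le q$. Multiplying $P$ by a constant, we may assume that $\sigma(E)=1$. By monotonicity, we may assume that $\alpha$ is small.

Apply Lemma~\ref{L:conc}(a) repeatedly with $\eta=\alpha/4$, removing $E'$ from $E$ each time. After $J\le\alpha^{-C}$ steps, the extension of what is left of $f$ exceeds $\alpha/4$ only on a set of measure at most $\alpha/4$.

Next let $\eta$ be a power of $\alpha$ so small that $J\eta\le\alpha/4$ and that each removed set, in its own frame, satisfies the first two conditions in Lemma~\ref{L:conc}(b). From each of these sets discard the part where the inverse Hessian, in that frame, has norm above a large power of $1/\eta$. By (b), the extension of each discarded part of $f$ exceeds $\eta$ only on a set of measure at most $\eta$.

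We have obtained a partition $E=E_*\cup E_1\cup\dots\cup E_J$ and a number $L=\alpha^{-C}\ge J$ such that
$$
|\{|\cA(f\chi_{E_*})|>\alpha/2\}|\le1,\qquad E_j\text{ is $(g_j,L)$-regular}.
$$

Apply Lemma~\ref{L:sparse} to the $g_j$, with a constant $C_1$ to be chosen. This gives $O(L^\eps)$ subfamilies. We estimate the level set of each at height $\beta\sim\alpha L^{-\eps}$. Fix one subfamily, with parameter $R$ and centers $g^k$. Assign each of its sets $E_j$ to a center within distance $\log R$ of $g_j$. Let $E^{(k)}$ be the union of the sets assigned to $g^k$, and put $f_k=f\chi_{E^{(k)}}$. By \eqref{E:frame}, $E^{(k)}$ is $(g^k,R^C)$-regular.

Let $X_k=\{|\cA f_k|>\beta/(2L)\}$. Then
\begin{equation}\label{E:split}
\Big\{\Big|\sum_k\cA f_k\Big|>\beta\Big\}\subset\bigcup_k\{|\cA f_k|>\beta/2\}\ \cup\ \bigcup_{k\ne k'}(X_k\cap X_{k'}).
\end{equation}
Use \eqref{E:lossy} with a sufficiently small exponent, depending on $\eps$ and $C_1$. Since $q_0-\frac{d+2}d\ge1$ and the $E^{(k)}$ are disjoint, the first union has measure $O(L^\eps\beta^{-q_0})$.

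By Lemma~\ref{L:reg}(c), $X_k$ is covered by $R^C$ translates of $(g^k)^TB(0,1)$, where $C$ does not depend on $C_1$. For $k\ne k'$, the matrix $g^{k'}(g^k)^{-1}$ has determinant $\pm1$, and it or its inverse has norm at least $R^{C_1}$. So it has a singular value at most $R^{-C_1/d}$. Translates of the two ellipsoids therefore intersect in volume $O(R^{-C_1/d})$. If $C_1$ is large, the second union in \eqref{E:split} has measure $O(1)$.

Summing over the subfamilies gives $|\{|\cA f|>\alpha\}|\lesssim\alpha^{-q_0-C\eps}$, which proves \eqref{E:weak}.
\end{proof}

\section{Wave packet decomposition}\label{S:packets}

We return to the setting of Theorem~\ref{T:broad}, and put $q=\frac{13}4$. Let $\xi$ and $\xi+h$ lie in one tile $\tau$. Integrating along the path given by quasiconvexity, we find
\begin{gather}
\label{E:C11}
P(\xi+h)-P(\xi)-\nabla P(\xi)\cdot h=O(|h|^2),\\
\label{E:lin1}
P(\xi+h)-P(\xi)=v_\tau\cdot h+O(\kappa^4|h|),\\
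\label{E:lin2}
\nabla P(\xi+h)-\nabla P(\xi)=M_\tau h+O(\kappa^4|h|).
\end{gather}
In particular, $\nabla P$ is $O(1)$-Lipschitz on $\tau$. No higher derivatives will be used.

Let $1\le r\le R$. A \emph{configuration $G$ at scale $r$} consists of an $r^{-1/2}$-separated set $\Theta_\tau\subset\tau$ for each tile, together with functions $G_\theta\in L^2(\R^3)$, $\theta\in\Theta_\tau$, whose Fourier supports lie in the boxes
\begin{equation}\label{E:box}
\{(s,\zeta):|\zeta-\theta|\lesssim r^{-1/2},\ |s-P(\theta)-v_\theta\cdot(\zeta-\theta)|\lesssim r^{-1}\},\qquad v_\theta=\nabla P(\theta).
\end{equation}
The constants in \eqref{E:box} will be enlarged only $O(1/\delta)$ times, and later implicit constants may depend on them. By Lemma~\ref{L:reg}(a), there are at most $R^C$ points $\theta$. Put
$$
G_\tau=\sum_{\theta\in\Theta_\tau}G_\theta,\qquad m_\theta=r^{-1}\|G_\theta\|_2^2,\qquad m(G)=\sum_\theta m_\theta.
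$$
We say that $G$ has \emph{density $\mu$} if $\sum_{v_\theta\in\omega}m_\theta\le\mu/r$ for every disc $\omega$ of radius $r^{-1/2}$. This implies $m(G)\lesssim\mu$.

Fix a real Schwartz function $\psi$ on $\R^2$ with Fourier support in the unit disc and $\sum_{k\in\mathbb Z^2}\psi(\cdot-k)^2=1$. For $T=(\theta,k)$, define
$$
\psi_T(t,x)=\psi(r^{-1/2}(x+tv_\theta)-k),\qquad G_T=\psi_T^2G_\theta,\qquad m_T=r^{-1}\|\psi_TG_\theta\|_2^2.
$$
We also write $T$ for the closed tube of radius $w=R^\delta r^{1/2}$ about the line $x+tv_\theta=r^{1/2}k$, and we call $v_\theta$ its velocity. For a set $\bS$ of tubes, let $m(\bS)=\sum_{T\in\bS}m_T$. Let $G_{\bS,\theta}$ and $G_{\bS,\tau}$ be the sums of the $G_T$, $T\in\bS$, that belong to $\theta$ and to $\tau$. Write $G_\bS=(G_{\bS,\tau})_\tau$.

Multiplication by $\psi_T$ preserves the form of \eqref{E:box}, and $\sum_km_{(\theta,k)}=m_\theta$. Bernstein's inequality gives $|G_T|\lesssim r^{-1/2}m_T^{1/2}|\psi_T|$. Using Cauchy--Schwarz, $\sum_k\psi_T^2=1$, and the bounded overlap of the boxes belonging to one tile, we obtain
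\begin{equation}\label{E:W}
\|G_{\bS,\theta}\|_2^2+r^2\|G_{\bS,\theta}\|_\infty^2\lesssim r\sum_{T=(\theta,k)\in\bS}m_T,\qquad\|G_{\bS,\tau}\|_2^2\lesssim r\,m(\bS).
\end{equation}
By the rapid decay of $\psi$,
\begin{equation}\label{E:tail}
\sum_{T\in\bS,\ y\notin T}|G_T(y)|\lesssim_M R^{-M}m(\bS)^{1/2}\qquad\text{for every }M.
\end{equation}

\begin{lemma}\label{L:rescale}
Let $r^{1/2}\le r'\le r$, and let $B'$ be a ball of radius $r'$. If $G$ has density $\mu$, then the functions $\varphi_{B'}G_{\bS,\tau}$ come from a configuration $G'$ at scale $r'$ with density $O(\mu)$ and $m(G')\lesssim m(\bS)$.
\end{lemma}

\begin{proof}
Take a maximal $r'^{-1/2}$-separated subset of $\Theta_\tau$, and assign each $\theta$ to a nearest point $\theta'$ of it. Put $G'_{\theta'}=\varphi_{B'}\sum_{\theta\to\theta'}G_{\bS,\theta}$. The support condition follows from \eqref{E:C11} and \eqref{E:lin2}. The summands have boundedly overlapping Fourier supports. Bernstein's inequality in $t$ gives
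$$
\|\varphi_{B'}G_{\bS,\theta}\|_2^2\lesssim r'\sup_t\|G_{\bS,\theta}(t,\cdot)\|_2^2\lesssim(r'/r)\|G_{\bS,\theta}\|_2^2.
$$
Hence $m'_{\theta'}$ is at most a constant times the total mass of the tubes of $\bS$ assigned to $\theta'$. Their velocities are $v_{\theta'}+O(r'^{-1/2})$, and both claims follow.
\end{proof}

The next lemma is the only step of the broad estimate that uses curvature in the sense of \eqref{E:good}.

\begin{lemma}\label{L:coplanar}
Let $Y$ be a Borel subset of a ball of radius $r$, and let $\gamma\ge r^{-1/2}$. Fix a grid of cubes $Q$ of side $r^{1/2}$. Suppose that, for each $Q$ meeting $Y$, the velocities of the tubes of $\bS$ meeting $Q$ lie within $\gamma$ of some line. Then
$$
\int_Y(\Br_1G_\bS)^q\lesssim(R^\delta\gamma r^{1/2})^C\,r^{1/16}\,m(\bS)^{q/2}.
$$
\end{lemma}

\begin{proof}
By \eqref{E:Br}, it suffices to estimate $\int_Y|G_{\bS,\tau}G_{\bS,\tau'}|^{13/8}$ for one good pair. Fix $Q$ meeting $Y$. Let $g_\theta$ be the part of $G_{\bS,\theta}$ coming from tubes that meet $Q$; the other tubes are negligible on $Q$ by \eqref{E:tail}. For $\theta\in\Theta_\tau$ and $\theta'\in\Theta_{\tau'}$, the function $\varphi_Qg_\theta g_{\theta'}$ has Fourier support within $O(r^{-1/2})$ of $\Xi(\theta)+\Xi(\theta')$.

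Suppose that two nonzero functions of this kind, indexed by $(\theta_1,\theta_1')$ and $(\theta_2,\theta_2')$, have overlapping Fourier supports. Let $h=\theta_2-\theta_1$, so that $\theta_1'-\theta_2'=h+O(r^{-1/2})$. Applying \eqref{E:lin1} in both tiles gives
$$
|(v_\tau-v_{\tau'})\cdot h|\lesssim\kappa^4|h|+r^{-1/2}.
$$
With $u$ as in \eqref{E:good}, it follows that
\begin{equation}\label{E:h}
h=su+O(\kappa^3|h|+\kappa^{-1}r^{-1/2})\qquad\text{for some }s\in\R.
\end{equation}
We also have
\begin{equation}\label{E:u}
|u\cdot(v_{\theta_2}-v_{\theta_1})|\lesssim\gamma+\kappa^3|h|.
\end{equation}
If $\gamma\ge\kappa^4$, this holds because $\nabla P$ varies by at most $\kappa^4$ on $\tau$. Otherwise the line in the hypothesis passes within $2\kappa^4$ of both $v_\tau$ and $v_{\tau'}$. Its unit normal is then $\pm u+O(\kappa^3)$, and \eqref{E:u} follows since $|v_{\theta_2}-v_{\theta_1}|\lesssim|h|$.

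Combining \eqref{E:lin2}, \eqref{E:h}, \eqref{E:u} and \eqref{E:good}, we get $\kappa^2|s|\lesssim\kappa^3|h|+\kappa^{-1}\gamma$. Since $\kappa$ is small, \eqref{E:h} now gives $|h|\lesssim\kappa^{-3}\gamma$. So each Fourier support meets $O((\kappa^{-3}\gamma r^{1/2})^2)$ others.

By Plancherel and \eqref{E:W},
$$
\int_Q\Big|\sum_{\theta,\theta'}g_\theta g_{\theta'}\Big|^2\lesssim(\kappa^{-3}\gamma r^{1/2})^2\,r^{-1/2}\sum_{T,T'\text{ meeting }Q}m_Tm_{T'},
$$
where $T$ and $T'$ belong to $\tau$ and $\tau'$ respectively. Such tubes make an angle $\gtrsim\kappa$, so at most $R^{C\delta}$ cubes meet both. Summing over $Q$,
$$
\int_Y|G_{\bS,\tau}G_{\bS,\tau'}|^2\lesssim(R^\delta\gamma r^{1/2})^Cr^{-1/2}m(\bS)^2.
$$
On the other hand, $\int|G_{\bS,\tau}G_{\bS,\tau'}|\lesssim r\,m(\bS)$ by \eqref{E:W}. H\"older's inequality with weights $\frac58$ and $\frac38$ finishes the proof.
\end{proof}

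\section{Induction}\label{S:ind}

We use three known geometric results in $\R^3$. A polynomial is \emph{nonsingular} if its gradient does not vanish on its zero set.

\begin{itemize}
\item[(G1)] \cite{G1} Given a non-negative integrable function and $D\ge1$, there is a product of nonsingular polynomials, of degree at most $D$, whose zero set has as its complement a union of $\sim D^3$ disjoint open sets on which the function has comparable integrals.
\item[(G2)] \cite{G1,G2} Let $Z$ be the zero set of a nonsingular polynomial of degree at most $D$. The points $z\in Z$ within distance $w$ of a given line, at which $T_zZ$ makes an angle greater than $\gamma$ with that line, are covered by $O_D(1)$ balls of radius $O(w/\gamma)$.
\item[(G3)] \cite{KR,Won} For such $Z$, the $O(\gamma)$-neighborhood of $Z$ inside a ball of radius $O(1)$ contains $O_{D,\delta}(\gamma^{-1-\delta})$ tubes of length $1$ and radius $\gamma$ with $\gamma$-separated directions.
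\end{itemize}

Put $a=\frac32+\delta$, so that $\frac q2-a=\frac18-\delta>0$.

\begin{proposition}\label{P:ind}
Let $j\ge0$ and $1\le r\le\min\{R,R^{(j+10)\delta}\}$. If $G$ is a configuration at scale $r$ with density $\mu$, and $B$ is a ball of radius $r$, then
$$
\int_B(\Br_{j+1}G)^q\lesssim_jR^{C\delta}m(G)^a\mu^{\frac18-\delta},
$$
with $C$ independent of $j$.
\end{proposition}

\begin{proof}
If $r\le R^{10\delta}$, apply Lemma~\ref{L:coplanar} with $\gamma=1$, and use $m(G)\lesssim\mu$. So let $j\ge1$ and $r>R^{10\delta}$, and assume the result for $j-1$.

By \eqref{E:tail}, we may keep only the finitely many tubes that meet $B$. For a set $\bS$ of these, let $I(\bS)=\int_B(\Br_{j+1}G_\bS)^q$. Let $\mathcal C$ be the maximum of
$$
I(\bS)\big/\big(m(\bS)^a\mu^{\frac18-\delta}\big)
$$
over sets with $m(\bS)>0$, and fix $\bS$ attaining it. We must show that $\mathcal C\lesssim R^{C\delta}$. Errors from \eqref{E:tail} contribute $O(1)$ to $\mathcal C$, because $m(\bS)\lesssim\mu$.

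Apply (G1) to $\chi_B(\Br_{j+1}G_\bS)^q$, with $D=D(\delta)$ to be chosen. Call the open sets $O_i$, and let $W_0$ be the closed $w$-neighborhood of the zero set.

\emph{The cellular case.} Suppose that at least half of $I(\bS)$ comes from outside $W_0$. Then $\gtrsim D^3$ of the sets $O_i\setminus W_0$ each carry $\gtrsim D^{-3}I(\bS)$. Let $\bS_i$ consist of the tubes of $\bS$ that meet $O_i\setminus W_0$. The axis of such a tube enters $O_i$, so each tube lies in at most $D+1$ of the $\bS_i$. Hence one of these cells has $m(\bS_i)\lesssim D^{-2}m(\bS)$. On it we may replace $\bS$ by $\bS_i$, by \eqref{E:Br} and \eqref{E:tail}. We obtain
$$
\mathcal C\le C'D^{3-2a}\,\mathcal C+O(1),
$$
with $C'$ absolute. Choose $D$ so that $C'D^{-2\delta}\le\frac12$. Then $\mathcal C\lesssim1$.

\emph{The algebraic case.} Otherwise, one nonsingular factor has a zero set $Z$ whose closed $w$-neighborhood $W$ carries $\gtrsim_DI(\bS)$. Put
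$$
r'=R^{-\delta}r,\qquad\gamma=w/r'=R^{2\delta}r^{-1/2}\le R^{-3\delta}.
$$
Cover $B$ by $O(R^{3\delta})$ boundedly overlapping balls $B'$ of radius $r'$. Call a tube of $\bS$ that meets $W\cap B'$ \emph{tangent} in $B'$ if both of the following hold:
\begin{itemize}
\item[(i)] the part of its axis in $4B'$ lies within $2w$ of $Z$;
\item[(ii)] its axis makes an angle at most $\gamma$ with $T_zZ$, for every $z\in Z\cap4B'$ within $4w$ of the axis.
\end{itemize}
Call it \emph{transverse} in $B'$ otherwise. Denote the two collections by $\bS^{\rm tan}_{B'}$ and $\bS^{\rm tr}_{B'}$. By \eqref{E:Br} and \eqref{E:tail}, up to a negligible error,
\begin{equation}\label{E:tt}
\Br_{j+1}G_\bS\le\Br_jG_{\bS^{\rm tr}_{B'}}+\Br_1G_{\bS^{\rm tan}_{B'}}\qquad\text{on }W\cap B'.
\end{equation}

A tube is transverse in only $O_D(1)$ balls. For failures of (ii), this follows from (G2). For failures of (i), note that the points of the axis within $2w$ of $Z$ form $O_D(1)$ intervals, and $4B'$ must contain an endpoint of one of them. By Lemma~\ref{L:rescale} and the inductive hypothesis, the transverse terms contribute at most a constant times
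$$
R^{C\delta}\mu^{\frac18-\delta}\sum_{B'}m(\bS_{B'}^{\rm tr})^a\lesssim R^{C\delta}\mu^{\frac18-\delta}m(\bS)^a.
$$
The power of $R$ has not increased.

For the tangent terms, let $Q$ be a grid cube meeting $W\cap B'$, and choose $z\in Z$ within $w$ of $Q\cap B'$. By (ii), the direction $(1,-v_\theta)$ of every tangent tube meeting $Q$ is within an angle $\gamma$ of $T_zZ$. Since $|v_\theta|\le1$, these velocities lie within $O(\gamma)$ of a line. So Lemma~\ref{L:coplanar} applies with $Y=W\cap B'$.

Moreover, (i) and (G3), rescaled by $r'$, show that the velocities of all the tubes in $\bS^{\rm tan}_{B'}$ lie in $O(\gamma^{-1-\delta})$ discs of radius $\gamma$. Thus
$$
m(\bS^{\rm tan}_{B'})\lesssim\gamma^{1-\delta}\mu\le R^{3\delta}r^{-1/2}\mu.
$$
Summing over $B'$, the tangent terms in \eqref{E:tt} contribute at most a constant times
$$
R^{C\delta}r^{1/16}m(\bS)^a(r^{-1/2}\mu)^{\frac18-\delta}\le R^{(C+1)\delta}m(\bS)^a\mu^{\frac18-\delta}.
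$$
This bound does not use the inductive hypothesis, so the exponent in the proposition may be fixed independently of $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:broad}]
Let $\Theta_\tau$ be a maximal $R^{-1/2}$-separated subset of $\tau$. Split $f\chi_\tau$ into disjointly supported pieces $f_\theta$, each supported within $R^{-1/2}$ of $\theta$. Let $B_k$ be the balls that make up $X$. By \eqref{E:C11}, \eqref{E:lin2} and Plancherel in $x$, the functions $G^k_\theta=\varphi_{B_k}\cE f_\theta$ form a configuration $G^k$ at scale $R$ with density $O(\mu)$.

Consider the operators $S_kh=\varphi_{B_k}\cE(h\chi_{U_R})$. They satisfy $\|S_k\|_{2\to2}^2\lesssim R$. For $k\ne k'$, Lemma~\ref{L:reg}(b) shows that $S_kS_{k'}^*$ has Hilbert--Schmidt norm $O(R^{C-C_0/2})$, which is $O(1)$ if $C_0$ is large. There are at most $R$ balls, so Schur's test gives $\sum_k\|S_kh\|_2^2\lesssim R\|h\|_2^2$. Applying this to each $f_\theta$, we get
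$$
\sum_km(G^k)\lesssim\|f\|_2^2.
$$
Take $j=\lceil1/\delta\rceil$ and $n=j+1$. Since $m(G^k)\lesssim\mu$, Proposition~\ref{P:ind} gives
$$
\int_X(\Br_nF)^q\lesssim R^{C\delta}\mu^{1/8}\sum_km(G^k)^{3/2}\lesssim R^{C\delta}\mu^{1/8}\|f\|_2^3.\qedhere
$$
\end{proof}

\section{Extensions and remarks}

The functions $Q(|\xi|)$ on $\R^2\setminus\{0\}$, with $Q$ any real polynomial of degree at most $N$, form a tame family. So in $\R^3$, for $q>\frac{13}4$, both the evenness and the positivity assumptions of \cite{St17} can be dropped without losing uniformity.

Other o-minimal structures give further examples \cite{vdDM}. Using restricted analytic functions, Theorem~\ref{T:main} applies to every compact real analytic surface in $\R^3$. Using the exponential function, it applies to flat phases such as $e^{-1/|\xi|}$. It also applies to $\sum_{i=1}^Na_i|\xi|^{k_i}$, uniformly in all real coefficients $a_i$ and all real exponents $k_i$.

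The exponent $\frac{13}4$ enters only through Theorem~\ref{T:broad}. Suppose that theorem held at some $q_0\in[3,\frac{13}4]$, with right side
$$
R^{C\delta}\|f\|_2^{2(q_0-2)}\mu^{2-q_0/2}.
$$
Since $q_0-2\ge1$ and $2-\frac{q_0}2\le\frac12$, the argument of Section~\ref{S:linear} would then give Theorem~\ref{T:main} for all $q>q_0$. We have not been able to obtain such an estimate from the methods of \cite{WW,DW,GLX,OAI}. The difficulty is that our tiles carry no useful lower bound on $|H|$. A model case is the boundary of a thin tube around a twisted cubic, whose natural wave packets are planks with rotating cross-sections.

\end{document}
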